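\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mult}{\operatorname{mult}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Isospectral nonarithmetic surfaces]{Commensurability of isospectral nonarithmetic hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two isospectral hyperbolic surfaces of finite area are commensurable, and in fact come from Sunada's construction, provided that they have one closed geodesic, of length $\ell$, for which $e^{\ell}$ is not a bi-Perron unit. This answers Reid's question for all surfaces except those whose traces are algebraic integers dominating their Galois conjugates. Together with the known arithmetic case, it gives a complete answer for quasi-arithmetic surfaces. The proof studies the closed geodesics which are almost extremal for a second absolute value, by induction on the complexity of the lamination they follow.
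\end{abstract}

\maketitle

\section{Introduction}\label{S:I}

Let $X_1=\Gamma_1\backslash\Hy$ and $X_2=\Gamma_2\backslash\Hy$ be connected orientable complete hyperbolic surfaces of finite area. They are called {\it isospectral} if they have the same number of primitive closed geodesics of each length; for closed surfaces this is equivalent to equality of the Laplace spectra. They are {\it commensurable} if they have a common finite cover. They form a {\it Sunada pair} if, after conjugation in $\mathrm{Isom}(\Hy)$, the groups $\Gamma_1$ and $\Gamma_2$ have finite index in a discrete group $\Delta$, and the permutation representations of $\Delta$ on $\Delta/\Gamma_1$ and $\Delta/\Gamma_2$ have the same character. Sunada pairs are isospectral \cite{Su}. We will investigate Reid's question (see \cite{R2}, \cite{FM}) of whether isospectral surfaces must be commensurable.

Call a real number $x>1$ a {\it bi-Perron unit} if it is an algebraic unit all of whose conjugates lie in the closed annulus $x^{-1}\leqslant|z|\leqslant x$.

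\vskip2mm

\noindent{\bf Theorem A.} {\it Let $X_1$ and $X_2$ be isospectral. Assume that $X_1$ has a closed geodesic, of length $\ell$, such that $e^{\ell}$ is not a bi-Perron unit. Then $X_1$ and $X_2$ form a Sunada pair. In particular, they are commensurable.}

\vskip2mm

We recall that $X_1$ is {\it quasi-arithmetic} if the squares of the traces of $\Gamma_1$ generate a totally real number field and are bounded under each nonidentity embedding of this field. This is so, for example, if they are rational.

\vskip2mm

\noindent{\bf Corollary B.} {\it Every surface isospectral to $X_1$ is commensurable with it in each of the following situations:

{\rm (i)} some trace of $\Gamma_1$ is not an algebraic integer;

{\rm (ii)} $X_1$ is quasi-arithmetic;

{\rm (iii)} $X_1$ is closed, and some Galois conjugate of its holonomy is the holonomy of a different marked hyperbolic structure.}

\vskip2mm

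The earlier commensurability theorems concern arithmetic groups. Reid \cite{R1} proved that isospectral arithmetic surfaces, such as those of Vign\'eras \cite{V}, are commensurable. Prasad and Rapinchuk \cite{PR1} treated arithmetic locally symmetric spaces by means of weak commensurability, and in \cite{PR2} they settled type $D_{2r}$, $r>2$, through embeddings of fields with involution into algebras with involution. Katz and McReynolds \cite{KM} recently obtained a converse to the construction of Vign\'eras for principal congruence surfaces. These arguments recover the ambient algebraic group from eigenvalues. For a nonarithmetic lattice, however, the ambient group does not determine the commensurability class. In a different direction, Wolpert \cite{W1} showed that a generic closed surface is determined by its spectrum (see also \cite{BLS}), and Futer and Millichap \cite{FM} found incommensurable hyperbolic $3$-manifolds which share arbitrarily long initial parts of their length spectra.

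Theorem A does not answer Reid's question in full. The question remains open for the nonarithmetic surfaces for which every $e^{\ell}$ is a bi-Perron unit. These form a countable set, which contains the covers of nonarithmetic triangle orbifolds.

We now outline the proof. The hypothesis provides a second absolute value, in terms of which the length of a closed geodesic determines its {\it defect}. Geodesics of bounded defect follow a lamination $\lambda$. We show that they can cancel in the difference of the two spectra only through isometries (Theorem \ref{T:C}). When $\lambda$ consists of closed leaves, this rests on the theorem of Evertse, Schlickewei and Schmidt \cite{ESS}. In general we pass to a very fine train track carrying $\lambda$. The lengths of its cycles are not rationally proportional with bounded coefficients, so the length of a geodesic determines an additional linear invariant. This leads to a new extremal problem with a simpler lamination, and we argue by induction. The lamination $\lambda$ is a version of the maximally stretched laminations of Thurston \cite{T2} and of Gu\'eritaud and Kassel \cite{GK}. The cutting and regluing of almost minimal orbits is borrowed from Aubry--Mather theory (cf.\ \cite{Mat}).

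\vskip2mm

{\bf Notation.} We set $X=X_1\sqcup X_2$. Closed geodesics are unoriented and need not be primitive; $\ell(\gamma)$ and $\mult(\gamma)$ denote the length and the multiplicity of $\gamma$. A {\it chart} is a locally isometric covering $\varphi$ of a component of $X$ by $\Hy$, of either orientation, and $\Gamma_\varphi$ is its deck group. A hyperbolic $\gamma\in\Gamma_\varphi$ defines a closed geodesic $\varphi(\gamma)$, denoted simply by $\gamma$ when the chart is fixed. Closeness of geodesics is measured in the unit tangent bundle. The letter $C$ denotes various constants, and $a\asymp b$ means that $a=tb$ with $C^{-1}\leqslant t\leqslant C$.

\section{The defect of a closed geodesic}\label{S:D}

In this section we define the defect and formulate the cancellation theorem, which is proved in \S\S\,\ref{S:M}--\ref{S:P}.

Hyperbolic elements $\gamma,h\in\Gamma_\varphi$ will be called {\it $\varepsilon$-tangent} if their oriented axes are $\varepsilon$-close at some point. Let $u$ be the cosine of the angle between the axes if they meet, and the hyperbolic cosine of their distance otherwise. Then $u-1=O(\varepsilon^2)$. For $x=e^{\ell(\gamma)/2}$ and $y=e^{\ell(h)/2}$ we have, in $\mathrm{SL}_2(\R)$,
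\begin{align}
\tr(\gamma h^N)&=xy^N+x^{-1}y^{-N}+\tfrac12(u-1)(x-x^{-1})(y^N-y^{-N}),\label{E:1}\\
\tr[\gamma,h]-2&=\tfrac14(u^2-1)(x-x^{-1})^2(y-y^{-1})^2.\label{E:2}
\end{align}
So, for small $\varepsilon$,
\begin{equation}\label{E:3}
\ell(\gamma h)-\ell(\gamma)-\ell(h)\asymp u-1.
\end{equation}
If the axes are distinct, the left side of (\ref{E:2}) is bounded away from zero, whence
\begin{equation}\label{E:4}
|u-1|\geqslant C^{-1}e^{-\ell(\gamma)-\ell(h)}.
\end{equation}
We say that $\gamma h$ is obtained from $\gamma$ by {\it inserting} $h$. Conversely, a closed geodesic which returns $\varepsilon$-close to itself splits as a product of two $O(\varepsilon)$-tangent ones.

Under the hypothesis of Theorem A there is an absolute value $|\cdot|_v$ on $\C$ with
$$
c:=\sup_\gamma\ \bigl|\log|e^{\ell(\gamma)}|_v\bigr|/\ell(\gamma)>1.
$$
Indeed, if $e^\ell$ has a conjugate outside the annulus, we use an automorphism of $\C$. If $e^\ell$ is not an algebraic unit, we use a large power of a nonarchimedean absolute value with $|e^\ell|_v\ne1$. Fix $o\in\Hy$ and an operator norm $\|\cdot\|_v$. As $\|p^n\|_v=O(n)$ for parabolic $p$, we have $\log\|g\|_v=O(1+d(o,go))$ on $\Gamma_\varphi$, so $c$ is finite. Set
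$$
\psi(\gamma)=c^{-1}\bigl|\log|e^{\ell(\gamma)}|_v\bigr|,\qquad F(\gamma)=\ell(\gamma)-\psi(\gamma)\geqslant0.
$$
We call $F$ the {\it defect}. It depends only on the length. For all $g\in\Gamma_\varphi$,
\begin{equation}\label{E:5}
|\tr g|_v\leqslant|\tr g|^c.
\end{equation}

\begin{lemma}\label{L:flat}
Given $R$, there is $\varepsilon>0$ with the following property. If $\gamma$ and $h$ are $\varepsilon$-tangent, and either $F(\gamma)+F(h)\leqslant R$ or $F(\gamma h)\leqslant R$, then
\begin{equation}\label{E:6}
F(\gamma h)-F(\gamma)-F(h)\asymp u-1.
\end{equation}
\end{lemma}
\begin{proof}
Constants will depend on $R$. We may assume that the axes are distinct. By (\ref{E:4}) the longer element, say $\gamma$, is then as long as we please.

Suppose first that $F(\gamma)+F(h)\leqslant R$. Then $|x-x^{-1}|_v\geqslant x^c/C$, and similarly for $y$. So (\ref{E:2}) and (\ref{E:5}) give $|u^2-1|_v\leqslant C|u-1|^c$. Formula (\ref{E:1}) remains true if we invert $x$ or $y$ and change the sign of $u$. In this way we arrange that $|x|_v>1$, and that the new value $u'=\pm u$ satisfies $|u'-1|_v\leqslant C|u-1|^c$.

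We claim that now $|y|_v\geqslant1$. Otherwise, let $M$ be the least positive integer for which $M\psi(h)$ exceeds a suitable large constant. It is bounded, since there are finitely many closed geodesics of bounded length. By (\ref{E:1}), $\psi(\gamma h^{-M})\geqslant\psi(\gamma)+M\psi(h)-1$, whereas
$$
\ell(\gamma h^{-M})\leqslant\ell(\gamma)+\max\bigl(0,\ M\ell(h)+\log|u-1|\bigr)+C.
$$
For small $\varepsilon$ this contradicts $\psi\leqslant\ell$. The claim and (\ref{E:1}) give $\psi(\gamma h)=\psi(\gamma)+\psi(h)+O(|u-1|^c)$. As $c>1$, (\ref{E:6}) follows from (\ref{E:3}).

If $F(\gamma h)\leqslant R$, it is enough to bound $F(\gamma)+F(h)$. When both elements are long, $\tr(\gamma h^{-1})/\tr(\gamma h)$ is small. By (\ref{E:5}), the first term on the right of $\tr\gamma\,\tr h=\tr(\gamma h)+\tr(\gamma h^{-1})$ then dominates for $|\cdot|_v$, which gives the bound. When $h$ is short, we apply this to $\gamma h^{1-M}$ and $h^M$ with $M$ bounded, and then use the first part.
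\end{proof}

Let $\lambda$ be a compact geodesic lamination in $X$. The components of a small neighborhood of $\varphi^{-1}(\lambda)$ divide $\varphi^{-1}(\lambda)$ into subsets which do not depend on the neighborhood. We call them the {\it sheets} of $\varphi$. A sheet, or the corresponding component of $\lambda$, is {\it thin} if it is a single geodesic, and {\it thick} otherwise. A thin sheet covers an isolated closed leaf, and we regard the commensurability class of the length of that leaf as part of its structure. The isometry group of a thick sheet is discrete, and contains the stabilizer of the sheet in $\Gamma_\varphi$ with finite index. So a thick sheet is a sheet of only finitely many charts. The same is true of a pair of distinct thin sheets.

The induction requires the following general setting.

\begin{defn}\label{D:S}
A {\it system} consists of a set $\cD$ of closed geodesics, a function $F$ on $\cD$ which is bounded below, a real function $\mu$ on closed geodesics which vanishes off $\cD$, a nonempty compact geodesic lamination $\lambda$, and a small $\varepsilon_*>0$. A closed geodesic which is everywhere $\varepsilon_*$-close to $\lambda$ is called a {\it loop}. We require the following.

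\vskip1mm

(S1) The sum of $\mu(\gamma)/\mult(\gamma)$ over all $\gamma$ with given $\ell(\gamma)$ and $F(\gamma)$ is zero.

(S2) Loops lie in $\cD$ and have $F\geqslant0$. The vectors tangent to $\lambda$ are the limits of vectors tangent to loops with $F\to0$. Given $R$ and $\varepsilon$, if $F(\gamma)\leqslant R$, then the part of $\gamma$ which is not $\varepsilon$-close to $\lambda$ has bounded length.

(S3) If a loop $h$ is $\varepsilon_*$-tangent to $\gamma$, then $\gamma\in\cD$ if and only if $\gamma h\in\cD$. Moreover, $\mu(\gamma h)=\mu(\gamma)$ if $h$ lies in a fixed subgroup $H_0(\Lambda)$ of finite index in the stabilizer of the sheet $\Lambda$ near its axis.

(S4) Either $\cD$ contains all closed geodesics and $F$ is the defect defined above, or the system is {\it discrete}. The latter means that $\psi:=\ell-F$ takes values in a discrete subgroup of $\R$, and that $\psi(\gamma h)=\psi(\gamma)+\psi(h)$ in the situation of (S3).
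\end{defn}

In a discrete system (\ref{E:6}) holds for insertion of loops without any bound on $F$. We always call $F$ the defect. After shrinking $H_0(\Lambda)$, we may assume that it is the same for all charts having $\Lambda$ as a sheet.

\begin{prop}\label{P:init}
Let $F$ be the defect defined by $v$, and let $\mu=1$ on $X_1$ and $\mu=-1$ on $X_2$. Let $\lambda$ be the set of limits of closed geodesics with $F\to0$. These data define a system, which we call the initial system.
\end{prop}
\begin{proof}
(S1) follows from isospectrality, and (S3), (S4) are clear. Set $D(g)=d(o,go)-(2/c)\log\|g\|_v$. As $\Gamma_\varphi$ spans $M_2$, we have $\|g\|_v\asymp\max_s|\tr gs|_v$, where $s$ runs over a finite subset of $\Gamma_\varphi$. So $D$ is bounded below. Moreover, if $D(g)$ is bounded and $g$ is large, some $gs$ is a long geodesic of bounded defect.

If $\gamma$ is cut, at points of a fixed compact set, into $N$ arcs represented by $g_1,\dots,g_N$, then $F(\gamma)\geqslant\sum D(g_i)-CN$. An excursion of length $t$ into a cusp has $D\geqslant(1-1/c)t-C$. Hence geodesics of bounded defect stay in a compact set. Also, $D(g)$ cannot tend to infinity with $g$, for then $F/\ell$ would be bounded away from zero. So there are arbitrarily long geodesics of bounded defect.

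Suppose that $F(\gamma)\leqslant R$ and that $\gamma$ returns $N$ times to a ball of radius $1/N$ in the unit tangent bundle. By Lemma \ref{L:flat}, it splits there into $N$ closed geodesics of total defect at most $R+O(1/N)$. One of them has defect $O(1/N)$, so for large $N$ the ball is close to $\lambda$. This proves that $\lambda$ is nonempty and that (S2) holds.

It remains to see that $\lambda$ is a lamination. Otherwise there are $h,h'$ with defects tending to $0$, lengths tending to infinity, and axes crossing at angles tending to some $\alpha\in(0,\pi)$. By (\ref{E:5}),
$$
|\tr h\,\tr h'|_v\leqslant|\tr hh'|^c+|\tr hh'^{-1}|^c.
$$
Dividing by $|\tr h\,\tr h'|^c$, we obtain in the limit $1\leqslant\cos^{2c}(\alpha/2)+\sin^{2c}(\alpha/2)$, which is false.
\end{proof}

A {\it marked geodesic} is a pair $(\gamma,J)$, where $\gamma\in\cD$ is given in some chart and $J$ is a nonempty $\gamma$-invariant set of sheets, each crossed by the axis of $\gamma$. A {\it realization} of it is a chart $\varphi$ such that the members of $J$ are sheets of $\varphi$, $\gamma\in\Gamma_\varphi$, $\varphi(\gamma)\in\cD$ and $F(\varphi(\gamma))=F(\gamma)$. The number $n(\gamma,J)$ of realizations is finite, and we set
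$$
m(\gamma,J)=\sum_{\text{realizations }\varphi}\mu(\varphi(\gamma)).
$$
We will repeatedly use the following counting principle. Up to a positive factor depending only on the symmetries of the configuration, such a sum over charts equals the sum, with weights $1/\mult$, over the marked closed geodesics in one isometry class.

\begin{thm}\label{T:C}
For every system and every $R$ there is $\theta>0$ such that $m(\gamma,J)=0$ whenever $F(\gamma)\leqslant R$ and $\gamma$ crosses a leaf of each member of $J$ at an angle less than $\theta$. For a discrete system, $\theta$ depends only on $\lambda$ and $\varepsilon_*$.
\end{thm}

\section{On geodesics of almost minimal defect}\label{S:M}

We fix a system and $R$. Choose $\theta$ so small that (S3) and (\ref{E:6}) apply to $O(\theta)$-tangent pairs of defect at most $R+1$. {\it Until the end of \S\ref{S:P}, we assume that Theorem \ref{T:C} fails for this $\theta$.} In this section we show that the counterexamples of almost minimal defect are paths in a graph of bounded size.

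We recall some facts about train tracks (cf.\ \cite{T1}, \S 8.9, and \cite{PH}). The complement of $\lambda$ has finitely many {\it spikes}. Each is isometric to a region $0<x<1$, $y>y_0$ in the upper half-plane, and has width $1/y$ at height $y$. For small $\delta$, let $U_\delta$ be the union of $\lambda$ with the parts of the spikes of width at most $\delta$. The horocyclic arcs extend to a foliation of $U_\delta$ by ties of length $O(\delta)$. Collapsing the ties gives a train track $\tau_\delta$, with one {\it fork} (cusp of the track) for each spike, and with lengths measured along the leaves. As $L=\log(1/\delta)$ increases, the forks move at unit speed and unzip the track. So the homotopy type of $\tau_\delta$ is constant and its total length is $O(L)$. The set of train paths changes only when two forks pass each other.

We view $\tau_\delta$ as a directed graph by taking both orientations of each branch. A closed path represents a loop, and two closed paths through one point are $O(\delta)$-tangent. By (S2), every edge lies on closed paths of arbitrarily small defect. So the components are strongly connected, and the closed paths at a vertex generate a subgroup of index at most two in the stabilizer of a sheet.

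\begin{lemma}\label{L:cross}
A closed geodesic which is not a multiple of a leaf, and which comes sufficiently close to a thick sheet, crosses it at an arbitrarily small angle.
\end{lemma}
\begin{proof}
A closed leaf in a thick component has a leaf spiralling onto it. The loops which follow that leaf must go away again, so another leaf spirals in the opposite sense. The two do not cross, so they lie on opposite sides. Thus no boundary leaf of a thick sheet is closed. Now our geodesic either crosses a nearby leaf, or follows a boundary leaf into a spike. In the latter case it leaves the spike through a side, at a small angle.
\end{proof}

A {\it break} is a complete geodesic, not a leaf, each end of which goes down a spike or spirals onto an isolated closed leaf. Given finitely many breaks, let $G_\delta$ be the graph obtained from $\tau_\delta$ by adding an edge for each oriented break. It is attached where the break reaches width $\delta$, or distance $\delta$ from the closed leaf. A closed path in $G_\delta$ consists of breaks and of {\it passes} in $\tau_\delta$, and each lifted pass determines a sheet. For small $\delta$, distinct closed paths represent distinct oriented closed geodesics.

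\begin{lemma}\label{L:comp}
Let $N$ be given and let $\delta$ be small.

{\rm (i)} A closed path in $\tau_\delta$ with at most $N$ edges has defect $O(\delta^2)$.

{\rm (ii)} Let $\gamma,\gamma'$ be closed paths in $G_\delta$ with the same nonempty cyclic sequence of breaks. If $F(\gamma)\leqslant R$ and $\gamma'$ has at most $N$ edges, then $F(\gamma')\leqslant F(\gamma)+O(\delta^2)$, uniformly in the breaks.

{\rm (iii)} Let $(\gamma,J)$ be marked, and let $h\in H_0(\Lambda)$, $\Lambda\in J$, be a closed path in $\tau_\delta$ which is $\varepsilon_*$-tangent to $\gamma$. Insert $h$, and translate the subsequent sheets by $h$. This changes neither the set of realizations nor $m$.
\end{lemma}
\begin{proof}
(i) Let the path be $e_1\cdots e_N$, and choose closed paths $e_ir_i$ of negligible defect. By successive insertions we obtain $(e_1\cdots e_N)(r_N\cdots r_1)$. Now apply (\ref{E:6}) and the inequality $F\geqslant0$ for loops.

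(ii) By deleting boundedly many closed subpaths we make all passes of $\gamma$ bounded. This increases $F$ by at most $O(\delta^2)$. If $p,p'$ are bounded passes with the same endpoints and $r$ is a bounded return path, then $prp'$ is obtained by an insertion from either. So the assertion follows from (i).

(iii) A chart having $\Lambda$ as a sheet has $h$ in its deck group. By (S3), only the condition on $F$ needs attention, and it is automatic if $F$ depends only on the length. In a discrete system we must see that $\psi(h)$ is the same in all these charts. By additivity we may assume that $h$ has a bounded number of edges. Then the values differ by $O(\delta^2)$ by (i), so they are equal.
\end{proof}

Given the breaks and a small $\delta_1$, mark each closed path $\gamma\in\cD$ of $G_{\delta_1}$ by the set $J$ of sheets of its passes. If $\gamma$ crosses its thin sheets and is not a multiple of a leaf, set
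$$
\rho(\gamma)=m(\gamma,J)/n(\gamma,J).
$$
Set $\rho=0$ on all other closed geodesics.

\begin{prop}\label{P:min}
One can choose finitely many breaks, and numbers $F_0$, $\eta>0$ and $\delta_1>0$, so that the following hold.

{\rm (a)} If $F_0<x<F_0+\eta$, then the sum of $\rho(\gamma)/\mult(\gamma)$ over all $\gamma$ of given length and of defect $x$ is zero.

{\rm (b)} $F_0$ is the infimum of $F$ on the support of $\rho$, and is not attained.

{\rm (c)} If $\rho(\gamma)\neq0$ and $F(\gamma)<F_0+\eta$, then $\gamma$ is a path in $G_\delta$ for $\delta=C(F(\gamma)-F_0)^{1/2}$.
\end{prop}
\begin{proof}
Let $J(\gamma)$ be the set of all sheets which $\gamma$ crosses at an angle less than $\theta$. Let $F_0\leqslant R$ be the infimum of $F(\gamma)$ over the pairs with $J\subset J(\gamma)$ and $m(\gamma,J)\ne0$.

\vskip1mm

{\it Step 1.} Consider such a pair with $F(\gamma)\leqslant R$. If $\gamma$ crosses a leaf of a member of $J$ at an angle $\alpha<\theta$, then
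\begin{equation}\label{E:7}
F(\gamma)\geqslant F_0+\alpha^2/C.
\end{equation}
To see this, choose one small crossing for each $\gamma$-orbit in $J$, beginning with the given one. At each of them insert a very long loop from $H_0$, of negligible defect, which approximates the crossed leaf. Loops near different sheets have disjoint axes, so the later crossings survive the earlier insertions, with angles $O(\theta)$. By (\ref{E:6}) the defect decreases by at least $\alpha^2/C$. By Lemma \ref{L:comp}(iii) the number $m$ is unchanged, and by Lemma \ref{L:cross} all marks are again crossed at angles less than $\theta$. This proves (\ref{E:7}). In particular, $F_0<R$.

\vskip1mm

{\it Step 2.} Let $m_0(\gamma,J)$ be the part of $m(\gamma,J)$ coming from the realizations with $J(\varphi(\gamma))=J$. Thus $m(\gamma,J)=\sum_{J'\supset J}m_0(\gamma,J')$. Call $\gamma$ {\it essential} if $m_0(\gamma,J(\gamma))\neq0$. In that case a maximal $J'\supset J(\gamma)$ with $m_0(\gamma,J')\ne0$ has $m(\gamma,J')\ne0$. So (\ref{E:7}) holds for all crossing angles $\alpha<\theta$ of an essential $\gamma$ with $F(\gamma)\leqslant R$. Also, $F_0$ is the infimum of $F$ on essential geodesics.

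\vskip1mm

{\it Step 3.} Let $F(\gamma)\leqslant R$, and suppose that all crossing angles of $\gamma$ which are less than $\theta$ are at most $\delta/C$, with $C$ large. We describe the shape of $\gamma$.

Fix $\delta_0$ much smaller than $\theta$. Extend $\lambda$ to a line field on $U_{\delta_0}$ by the lines $x=\mathrm{const}$ in the spikes. Along a geodesic in a spike, the angle $\alpha$ with this field satisfies $\sin\alpha=y/r$, with $r$ constant, and $|dx|=\tan\alpha\,|dy|$. If $\alpha<\theta/2$ somewhere, then $\gamma$, followed towards increasing $y$, leaves through a side at an angle less than $\theta$. Hence $\alpha\leqslant\delta/C$ during the whole visit, and $x$ varies by at most $2/C$ in the part of width at least $\delta$.

Call a visit to this part {\it lateral} if $x$ comes within $C^{-1/2}$ of $0$ or $1$, and {\it central} otherwise. A central visit runs from width $\delta_0$ to width $\delta$ without touching the sides. A lateral visit which reaches width $\delta_0$ follows a boundary leaf into the next spike. Being almost tangent to the fields of both spikes, $\gamma$ is then $O(\delta/C)$-close to that leaf, and the next visit is again lateral. So, starting from a small crossing with a thick sheet, we can push $\gamma$ into $U_\delta$, transversally to the ties, until we reach a central visit. This gives a pass. A small crossing with a thin sheet gives a pass as well.

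Outside the passes and their approaches from distance $\delta_0$, there is no small crossing. By Lemma \ref{L:cross} and (S2), the remaining part of $\gamma$ consists of boundedly many arcs of bounded length and boundedly many {\it windings}. A winding is a long arc which follows an isolated closed leaf without crossing it. Straightening the portions between the passes gives breaks. Thus, if $J(\gamma)\ne\emptyset$, then $\gamma$ is a path in some $G_\delta$. Its sequence of breaks lies in one of finitely many families, whose members differ only in the numbers of turns in the windings. If $J(\gamma)=\emptyset$, then $\gamma$ itself lies in one of finitely many such families, or is a multiple of a leaf.

\vskip1mm

{\it Step 4.} For a winding we have $u>1$, so by (\ref{E:6}) adding a turn increases $F$. Every sequence of vectors of nonnegative integers has a nondecreasing subsequence. Hence the defects of geodesics with $J(\gamma)=\emptyset$ and $F(\gamma)\leqslant R$ contain no strictly decreasing sequence. For small $\eta$, none of them lies in $(F_0,F_0+\eta)$.

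Next, we claim that essential geodesics with defect close to $F_0$ have bounded windings. If not, take essential $\gamma_1,\gamma_2,\ldots$ in one family, with $F(\gamma_k)\to F_0$ and with nondecreasing, unbounded numbers of turns. By Steps 2 and 3, $\gamma_k$ is a path at a scale $\delta(k)\to0$, and we may assume that $\delta(1)$ is small. Replace each pass of $\gamma_1$ by a pass in $\tau_{\delta(k)}$ with boundedly many edges and with the same class modulo $H_0$. This can be done by insertions and deletions at the scale $\delta(1)$. So it preserves the nonvanishing of $m(\gamma_1,J')$ from Step 2, and the marks are still crossed at small angles. The resulting geodesic therefore has defect at least $F_0$. Adding turns until its breaks are those of $\gamma_k$ increases the defect by at least a positive constant independent of $k$. For large $k$ this contradicts Lemma \ref{L:comp}(ii).

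\vskip1mm

{\it Step 5.} For small $\eta$, essential geodesics with $F<F_0+\eta$ thus have only finitely many breaks. We add the breaks of all their realizations. These have bounded length between the points at distance $\delta_0$ from their sheets, so they are still finite in number.

Let $\gamma$ be a path in $G_{\delta_1}$ as in the definition of $\rho$, with $F(\gamma)<F_0+\eta$, marked by $J$. For small $\delta_1$ we have $J\subset J(\gamma)$. If a realization crosses a further sheet at an angle less than $\theta$, it does so inside a break, and the angle is bounded below. By (\ref{E:7}), the corresponding $m_0$ vanishes when $\eta$ is small. So $m(\gamma,J)=m_0(\gamma,J)$. Now (b) and (c) follow from Steps 1--3. The sum in (a) and the sum in (S1) have the same contribution from each isometry class, which proves (a).
\end{proof}

From now on we disregard multiples of leaves. Two closed paths have the same {\it type} if they are related by insertions and deletions of closed paths of the track lying in the groups $H_0$. By Lemma \ref{L:comp}(iii), $\rho$ is constant on each type. A geodesic of defect at most $R$ has boundedly many breaks, so only finitely many types contain such geodesics. Call a type {\it minimal} if $\rho\neq0$ on it and the infimum of $F$ on it is $F_0$. Decreasing $\eta$, we may assume that only minimal types occur in (c). By (c) and Lemma \ref{L:comp}, a minimal type contains paths in every $G_\delta$ with boundedly many edges, and any such path has defect $F_0+O(\delta^2)$. We delete from $G_\delta$ the components of the track, and the breaks, which no minimal type uses.

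\section{Twists along short cycles}\label{S:T}

We now work in an ultrapower ${}^*\R$ of $\R$ and take $\delta$ infinitesimal. The symbol $O(\cdot)$ refers to standard constants, and ``finite'' means standard finite. The graph $G_\delta$ is finite, and a path in it is {\it standard} if it has finitely many edges. Let $\cW$ be the set of closed geodesics with
$$
\rho\ne0,\qquad \ell=O(L),\qquad F=F_0+O(\delta^2).
$$
It contains all standard paths of minimal type, and its members are paths in $G_{\sqrt\delta}$. By (S4), geodesics of equal length and infinitely close defects have equal defects.

A {\it short cycle} is a primitive closed path of the track whose length divided by $L$ is infinitesimal. By (\ref{E:4}), two short closed paths through one point commute. So short cycles are disjoint simple cycles of the directed graph, and are finite in number. They are $O(\delta)$-close to a lamination, so (\ref{E:4}) also shows that their distinct axes are disjoint. The sets of short cycles of $\tau_{\delta^K}$ decrease with $K$. Replacing $\delta$ by a standard power, we may thus assume that $\tau_\delta$ and $\tau_{\sqrt\delta}$ have the same short cycles. These have defect $O(\delta^2)$.

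Let $\gamma\in\cW$ not be a multiple of a short cycle. A {\it run} of $\gamma$ is a visit to a short cycle in $G_{\sqrt\delta}$. It has an axis, and a {\it period}, namely the least translation length along this axis in $H_0$. The geodesic $\gamma$ crosses the axis. Otherwise we could delete turns until the run has length about $L/2$, and by (\ref{E:6}) the defect would fall below $F_0$. Inserting a period shows in the same way that the crossing angle is $O(\delta)$.

\begin{prop}\label{P:twist}
Let $\gamma\in\cW$ have a run. Consider the charts $\varphi$ for which $\varphi(\gamma)$ lies in $\cW$ and has the same axes of runs as $\gamma$, the ratios of corresponding periods being standard rational numbers. These charts are finite in number, and $\sum_\varphi\rho(\varphi(\gamma))=0$.
\end{prop}

We use the following theorem \cite{ESS}. For a subgroup of $(\C^\times)^k$ of rank $r$, the number of solutions in it of $c_1z_1+\cdots+c_kz_k=1$ with no vanishing subsum is bounded in terms of $k$ and $r$ alone. Splitting a vanishing sum into minimal vanishing subsums gives the well-known consequence that we need. {\it The zero set in $\Z^d$ of a sum $\sum_{i\leqslant k}c_ie^{l_i(j)}$, where the $l_i$ are real linear forms, is a union of cosets of subgroups, whose number is bounded in terms of $k$ and $d$.} Since the bound is uniform, this holds in the ultrapower.

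\begin{proof}
Let $A_1,\dots,A_r$ be the axes of the runs met in one period of $\gamma$. Suppose that $A_i$ is crossed at time $t_i$, at an oriented angle $\alpha_i\in(0,\pi)$. Write $\gamma=\mathrm{diag}(e^{\ell/2},e^{-\ell/2})$ and
$$
N_i=\begin{pmatrix}\cos\alpha_i&e^{t_i}\sin\alpha_i\\ e^{-t_i}\sin\alpha_i&-\cos\alpha_i\end{pmatrix},\qquad
P(s)=\tr\bigl(e^{s_1N_1/2}\cdots e^{s_rN_r/2}\gamma\bigr).
$$
Thus $P(s)$ is the trace of $\gamma$ twisted by $s_i$ along $A_i$. Consecutive axes are disjoint, so the transition matrices between their eigenbases can be taken positive. Hence
$$
P(s)=\sum_{\epsilon\in\{\pm1\}^r}c_\epsilon e^{\epsilon\cdot s/2}\quad\text{with all }c_\epsilon>0.
$$
As in Wolpert's twist formulas \cite{W2}, we have $\tr(N_i\gamma)=2\cos\alpha_i\sinh(\ell/2)$ and, for $i<j$,
$$
\tr(N_iN_j\gamma)=2\cos\alpha_i\cos\alpha_j\cosh(\ell/2)+2\sin\alpha_i\sin\alpha_j\cosh(\ell/2-t_j+t_i).
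$$
So $P$ determines $\ell$, the angles, and the distances between the crossing points on the circle $\R/\ell\Z$. Therefore it determines the configuration $(\gamma^{\pm1};A_1,\dots,A_r)$ up to isometry. This remains true if $P$ is known only up to permutations and sign changes of the variables, since the positivity of the last term forces all signs to agree.

Let $S(\gamma)$ be the set of charts in which $\gamma$ gives a member of $\cW$ having each $A_i$ as the axis of a run, with a period dividing a standard multiple of the given one. For a standard vector $n$ of positive integers, let $\gamma(n)\in\cW$ be obtained by inserting $n_i$ periods in the $i$-th run. We claim that for a suitable $n$, {\it the members of $\cW$ of length $\ell(\gamma(n))$ are finite in number, and are exactly the $\varphi(\gamma(n))$ with $\varphi\in S(\gamma)$.}

A path of length $O(L)$ has finitely many edges outside short cycles. So the members of $\cW$ of length at most $\ell+L$ arise from finitely many members $\gamma'$ by inserting or deleting periods. Let $P'$ be the twist function of $\gamma'$, and let the vector $j$ count the inserted periods. Equality of traces is an exponential equation in $(n,j)$, whose solutions form finitely many cosets. The projection of each coset meets the standard $\Z^r$ in a coset of finite index, a coset of rank less than $r$, or the empty set. Choose $n$ sufficiently divisible and outside the cosets of smaller rank.

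Any solution $(n,j)$ then lies in a coset whose projection contains a translate of $d\Z^r$, for some standard $d$ dividing $n$. On this coset the equation holds identically. So, after translation of the variables, $P(s)=P'(Ms)$ for a matrix $M$ and all $s$. All coefficients are positive, so the signed sums of the rows of $M$ are exactly the vertices of the cube $[-1,1]^r$. Hence each nonzero row is parallel to an edge of the cube. No two are parallel, for that would produce a point which is not a vertex. The nonzero rows are therefore $\pm e_1,\dots,\pm e_r$.

By the first paragraph, an isometry matches $\gamma(n)$ and its runs with the given member and $r$ of its runs. The periods of the latter divide $d$ times those of the former. (Multiples of short cycles are excluded by the same formulas, as they would give $\sin\alpha_i=0$.) Deleting the inserted turns, we obtain a chart in $S(\gamma)$. Conversely, as $n$ is sufficiently divisible, these turns can be inserted in every chart of $S(\gamma)$. Neither operation changes $\rho$. Finally, a coset contains at most one solution with given $n$, since $P'$ is constant on no line. This proves the claim, and shows that $S(\gamma)$ is finite.

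Divide the members of $\cW$ of length $\ell(\gamma(n))$ into classes by the relation in the statement. By Proposition \ref{P:min}(a), the sums of $\rho/\mult$ over the classes add up to zero. A class other than that of $\gamma(n)$ is the class of some $\varphi(\gamma(n))$ with $S(\varphi(\gamma))\subsetneq S(\gamma)$. By induction on $|S(\gamma)|$, its sum vanishes. So the sum over the class of $\gamma(n)$ vanishes too, which is the assertion.
\end{proof}

\section{Proof of the cancellation theorem}\label{S:P}

We first show that an isometry which matches a sufficiently random path must match all of its sheets. For this we need a form of B.\,H.~Neumann's covering lemma for semigroups.

\begin{lemma}\label{L:N}
Let $h_1,\dots,h_d$ generate a group $H$, and let $\varepsilon>0$. There is a finitely supported probability measure on positive words in the $h_i$ which gives mass less than $\varepsilon$ to every coset of every subgroup of infinite index.
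\end{lemma}
\begin{proof}
Choose a length uniformly from $1,\dots,n$, and then a uniform word of that length. On an infinite transitive $H$-set, let $f$ be the resulting distribution of the image of a point, and let $T$ be the average of the $h_i$. Then
$$
\sum\nolimits_i\|h_if-f\|_2^2=2d\,\langle f-Tf,f\rangle\leqslant4d/n.
$$
If $f\geqslant\varepsilon$ somewhere, then $f\geqslant\varepsilon/2$ at $\varepsilon\sqrt{n/d}/4$ points or more. This is impossible for large $n$.
\end{proof}

Define the {\it size} of a sheet $\Lambda$ to be the maximum, over $x\in\Lambda$, of the area of the part of the $r$-neighborhood of $\Lambda$ inside the ball $B(x,D)$. Here $r$ is small and $D$ is large. If $\Lambda\subsetneq\Lambda'$ are sheets of two charts, then $\Lambda'$ has strictly larger size. Indeed, $\Lambda'$ has a point whose distance from $\Lambda$ lies between $2r$ and $1$, and by cocompactness this point is within $D-1$ of a maximizing $x$.

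Let $\cK$ be a nonempty set of thick components used by minimal types. Among the paths of minimal type with a pass through $\cK$, consider those with the fewest breaks. Among these, call a path {\it $\cK$-extremal} if the sum of the sizes of its passes is largest. This depends only on the type.

The next lemma will be used both for infinitesimal $\delta$, with standard paths, and for a small real $\delta$.

\begin{lemma}\label{L:rec}
Let $w_0$ be a $\cK$-extremal path in $G_\delta$, let $\pi$ be a lifted part of one of its passes, and let $\Phi$ be a finite set of charts. By insertions outside $\pi$ one can obtain a path $w$ of the same type, starting with $\pi$, with the following property. If $\varphi\in\Phi$, and $\varphi(w)$ is a path of minimal type with $F(\varphi(w))=F(w)$, then each sheet of $w$ is contained in a sheet of $\varphi$. If, in addition, $\varphi(w)$ has a pass through $\cK$, then $\rho(\varphi(w))=\rho(w)$.
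\end{lemma}
\begin{proof}
At a vertex of the $i$-th pass choose finitely many closed paths in $H_0$ which generate a subgroup $H_i$ of finite index in the stabilizer of the sheet. (In the ultrapower, $H_i$ is the group of standard words in these paths.) We insert there a path $q_i\in H_i$, to be specified below, followed by an independent random word $h_i$ from Lemma \ref{L:N}.

Call $\varphi$ {\it good} if, for each $i$, the conjugate of $H_i$ attached to the $i$-th pass of $w$ meets $\Gamma_\varphi$ in a subgroup of finite index. The condition for $i$ does not depend on $h_i$. If it fails, then, with the other words fixed, the relation $w\in\Gamma_\varphi$ confines $h_i$ to a coset of a subgroup of infinite index. So we can choose the measures, independently of the $q_i$, in such a way that with positive probability every $\varphi\in\Phi$ with $w\in\Gamma_\varphi$ is good.

Identify the $i$-th sheet of $w$ with that of $w_0$. By induction on $i$, the maps $f$ from this sheet to $X$ induced by good charts belong to a finite list, independent of the inserted words. They are all invariant under one normal subgroup of finite index in $H_i$. In the ultrapower their images are standard sets. This is because a given nonelementary group lies in $\Gamma_\varphi$ for only finitely many charts, and there are finitely many closed geodesics of bounded length.

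If $F$ depends only on the length, then $f$ preserves the defects of loops, so by (S2) its image lies in $\lambda$. Suppose that the system is discrete and that the image of some $f$ does not lie in $\lambda$. In the corresponding finite cover of the track there are closed paths $q$ of arbitrarily small defect whose images under $f$ pass at a definite distance from $\lambda$. In the ultrapower, any standard closed path through all edges of the cover will do. We choose $q_i$ to be closed in this cover and to contain $q^N$ for each such $f$, with $F(q)\leqslant1/N$ and with bounded connecting paths. Then $F(w)$ is bounded independently of $N$. If $\varphi$ induced $f$, then $\varphi(w)$ would spend time at least $N/C$ away from $\lambda$. For large $N$ this contradicts (S2), which proves the first assertion.

Every break of $\varphi(w)$ has a point at a definite distance from $\lambda$. So it occurs within bounded distance of the middle of a break of $w$. Hence $\varphi(w)$ has at most as many breaks as $w$. If it passes through $\cK$, extremality shows first that the numbers are equal, and then that the corresponding sheets are equal. The lengths attached to thin sheets are commensurable because $\varphi$ is good. Thus $\varphi$ is a realization of $w$ with its marking, and $\rho(\varphi(w))=\rho(w)$.
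\end{proof}

\noindent{\it Proof of Theorem \ref{T:C}.} We argue by induction on the number of spikes of $\lambda$, keeping the notation of \S\ref{S:T}. There are three cases, and only the first can occur when there are no spikes.

\vskip2mm

{\it Case 1. Minimal types use only thin components.} Then the runs are the passes. So the charts in Proposition \ref{P:twist} are realizations of $\gamma$, and every term of the sum equals $\rho(\gamma)\neq0$. This is a contradiction.

\vskip2mm

{\it Case 2. Some thick component used by a minimal type contains a short cycle.} Let $\cK$ be the set of such components. Choose a standard $\cK$-extremal $w_0$ with a pass containing two consecutive runs, and let $\pi$ contain them. Let $\Phi$ be the set of charts in which their two axes are the axes of consecutive runs of a member of $\cW$. The path between the runs has length at most a fixed standard multiple of $L$ and meets no short cycle, so $\Phi$ is finite.

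Take $w$ from Lemma \ref{L:rec}. For each chart $\varphi$ in Proposition \ref{P:twist}, applied to $w$, the sheet of $\pi$ lies in a sheet of $\varphi$. That sheet is thick and carries a short cycle, so $\varphi(w)$ passes through $\cK$. Again all terms of the sum equal $\rho(w)\ne0$, a contradiction.

\vskip2mm

{\it Case 3. Minimal types use thick components, and none of these contains a short cycle.} We will construct a discrete system with fewer spikes.

A passing of forks between the scales $\delta$ and $\delta^2$ corresponds to a path of length at most $2L$ joining two forks of $\tau_\delta$. There are finitely many such paths. Replacing $\delta$ by a standard power, we may assume that no passing occurs between $\delta$ and any standard multiple of $\delta$. By Proposition \ref{P:min}(c), the thick passes of all members of $\cW$ are then standard paths in $\tau_\delta$.

The runs are now the thin passes. Let $a(\gamma)$ be the multiset of the standard parts of $\alpha/\delta$, where $\alpha$ ranges over their acute crossing angles. It is unchanged by insertions in thick passes, since these take place infinitely far from the runs. Let $w$ be a standard path of minimal type whose thin passes have sufficiently many turns. Then all $\gamma\in\cW$ with $a(\gamma)=a(w)$ are standard paths in $G_\delta$. For each length $l$,
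\begin{equation}\label{E:8}
\sum_{\gamma\in\cW,\ \ell(\gamma)=l,\ a(\gamma)=a(w)}\rho(\gamma)/\mult(\gamma)=0.
\end{equation}
If $w$ has a run, this follows from Proposition \ref{P:twist}. If not, it follows by subtraction from Proposition \ref{P:min}(a).

For a standard closed path $\gamma$, let $\kappa(\gamma)$ be the class of $\ell(\gamma)$ in the $\Q$-vector space ${}^*\R/O(\delta)$. It is additive under insertion. {\it The values of $\kappa$ on closed paths in the thick components do not lie on one line.} Indeed, length along the leaves defines a nonzero real homomorphism $\omega$ on the integral homology of the directed track, independent of $\delta$. On standard closed paths $\ell=\omega+O(\delta)$. If the values lay on one line, there would be an infinite number $b$ such that $\omega\in b\Z+O(\delta)$ on these paths. Their standard combinations include a basis of the homology whose coordinates in a fixed basis are $O(L)$. By Cramer's rule, $\omega$ would take values in $b\,{}^*\Z+O(\delta L^C)$ on standard classes. A nonzero standard real number is not of this form.

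So these values generate a pointed polyhedral cone of dimension at least two. Choose $\xi$ spanning an extreme ray, and a linear functional which is nonnegative on the cone and vanishes exactly on this ray. Let $\tau'$ be the union of the closed paths in the thick components with $\kappa$ on the ray. Every closed path in $\tau'$ has $\kappa$ on the ray, so $\tau'$ is a proper subtrack of the thick part. Let $\cP(w)$ be the set of standard paths $\gamma$ of minimal type with
$$
a(\gamma)=a(w)\quad\text{and}\quad\kappa(\gamma)-\kappa(w)\in\Q\xi.
$$
The same functional shows that members of $\cP(w)$ have at most a certain number $N(w)$ of edges outside $\tau'$.

We now return to a real value of $\delta$. Label the edges of $G_\delta$ by matrices in such a way that a closed path is represented by the product of its labels. Consider the entries of these matrices. If the system is discrete, consider also finitely many values of $\psi$ which determine, by additivity, its values on paths of minimal type. The ideal of polynomial relations over $\Q$ among all these numbers is finitely generated. So {\it all} these relations hold in almost every coordinate of the ultrapower. We fix such a coordinate, in which the graph, its finite covers defined by $H_0$, and the types are also the same. From now on lengths and defects are computed in this coordinate, while $\kappa$ and $\cP(w)$ keep their previous meaning. Paths which had equal lengths, or equal values of $\psi$, still do.

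Let $k$ be a rational linear functional with $k(\xi)>0$. Set $F'=\ell-t\,k\circ\kappa$, where $t>0$ is chosen so that the infimum of $F'/\ell$ over closed paths in $\tau'$ is zero. Let $\cD'$ consist of the closed paths with at most $N(w)$ edges outside $\tau'$, and let $\mu'$ be the restriction of $\rho$ to $\cP(w)$. Let $\lambda'$ be the set of limits of closed paths in $\tau'$ with $F'\to0$. We check that this is a discrete system.

Condition (S4) is clear, and (S1) follows by adding equations (\ref{E:8}). A member of $\cD'$ differs by boundedly many edges from a union of boundedly many closed paths in $\tau'$, so $F'$ is bounded below. The splitting argument of Proposition \ref{P:init} now needs no bound on the defect. It shows that $\lambda'\neq\emptyset$ and gives (S2). If two closed paths in $\tau'$ cross, their lifts share a point of the track, so one can be inserted in the other. By (\ref{E:3}), a crossing in $\lambda'$ would therefore produce a closed path in $\tau'$ with $F'<0$. So $\lambda'$ is a lamination. Geodesics sufficiently close to $\lambda'$ are carried by $\tau'$, and paths whose geodesics are sufficiently tangent have a long common subpath. This gives (S3), with the subgroups cut out by the groups $H_0$. Neither $\lambda'$ nor the new $\varepsilon_*$ depends on $w$.

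The two sides of a spike of $\lambda'$ separate at a fork of $\tau'$, and no fork serves two spikes. The number of forks of a track is $-2$ times its Euler characteristic, so $\tau'$ has fewer forks than $\tau_\delta$. Hence $\lambda'$ has fewer spikes than $\lambda$. By induction, Theorem \ref{T:C} holds for all the new systems, with one angle $\theta'$.

It remains to choose $w$. Let $\cK$ be the set of components whose tracks carry a part of $\lambda'$. Let $w_0$ be $\cK$-extremal, with sufficiently many turns in its thin passes. Take a component of $\lambda'$ carried by a component which $w_0$ uses.

If this component of $\lambda'$ is thick, let $\pi$ follow a long segment of a nonclosed leaf. By Lemma \ref{L:cross}, every closed path containing $\pi$ crosses the corresponding sheet of $\lambda'$ at a very small angle. If it is a closed leaf $h$, then $h$ is not a leaf of $\lambda$, and by Lemma \ref{L:cross} some leaf of $\lambda$ crosses it. We insert a high power of $h$ into a long segment of that leaf, and let $\pi$ contain this path twice. Every closed path containing $\pi$ then crosses two given lifts of $h$ at very small angles.

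In either case, only finitely many charts have the chosen one or two sheets as sheets of $\lambda'$. Let $\Phi$ be the set of these charts. Insert into $w_0$ a closed path from $H_0$ which contains $\pi$, and then take $w$ from Lemma \ref{L:rec}. Theorem \ref{T:C}, for the system defined by $\cP(w)$, gives
$$
\sum\nolimits_\varphi\mu'(\varphi(w))=0,
$$
where $\varphi$ runs over a subset of $\Phi$ containing the original chart. For a nonzero term, $\varphi(w)$ lies in $\cP(w)$ and has the same $\ell$ and $F'$ as $w$, hence the same $\kappa$. So $F(\varphi(w))=F(w)$. This is clear if $F$ depends only on the length; in a discrete system, the two values of $\psi$ were infinitely close in the ultrapower, hence equal. Moreover, $\varphi(w)$ follows $\lambda'$ for a long time, so it passes through $\cK$. By Lemma \ref{L:rec}, every nonzero term equals $\rho(w)\ne0$. This contradiction completes the proof. \hfill$\Box$

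\section{Application to isospectral surfaces}\label{S:A}

\noindent{\it Proof of Theorem A.} We apply Theorem \ref{T:C} to the initial system. Write $\mu(\varphi)=\pm1$ according to the component covered by $\varphi$. Fix a chart $\varphi_0$ having a sheet $\Lambda$. We first find a finite set $\Phi\ni\varphi_0$ of charts, and half-planes $P,P'$ with $\overline{P'}\subset P$ (closures being taken in the closed disc), such that
\begin{equation}\label{E:9}
\sum_{\varphi\in\Phi,\ y\in\Gamma_\varphi}\mu(\varphi)=0\quad\text{for all }y\in Y:=\{y\in\mathrm{PSL}_2(\R)\mid y\overline P\subset P'\}.
\end{equation}
We only need to consider those $y$ which lie in some $\Gamma_\varphi$, $\varphi\in\Phi$.

If $\Lambda$ is thick, let $\Phi$ consist of the charts having it as a sheet. Then (\ref{E:9}) holds for every $y$. Indeed, take loops $h\in H_0(\Lambda)$ whose defects tend to zero and whose axes tend to a nonclosed leaf. As $H_0(\Lambda)$ spans $M_2$, some $s$ from a fixed finite subset of $H_0(\Lambda)$ satisfies $|\tr(hysh)|_v\geqslant\|h^2\|_v/C$. So $\gamma=hysh$ has $\psi(\gamma)\geqslant2\ell(h)-C$, while it moves $o$ by at most $2\ell(h)+C$. Hence $\gamma$ has bounded defect, and its axis tends to the same leaf. By Lemma \ref{L:cross} and Theorem \ref{T:C}, $m$ vanishes for $\gamma$ marked by the orbit of $\Lambda$. This is (\ref{E:9}).

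If $\Lambda$ is thin, take another thin sheet $\Lambda'$ of $\varphi_0$, and let $\Phi$ consist of the charts having both as sheets. Let $P'\subset P$ be the nested half-planes bounded by $\Lambda'$ and $\Lambda$. Let $a$ and $a'$ generate $H_0(\Lambda)$ and $H_0(\Lambda')$. For $y\in Y$, the element $\gamma=a^Na'^Ny$ crosses $\Lambda$ and $a^N\Lambda'$ at angles tending to zero as $N\to\infty$. Its trace is an exponential sum whose four coefficients are nonzero, and $F(a)=F(a')=0$. So its defect is bounded, and Theorem \ref{T:C} again gives (\ref{E:9}).

For an arithmetic surface every $e^\ell$ is a bi-Perron unit. So $\Gamma_{\varphi_0}$ is nonarithmetic, and by a theorem of Margulis (\cite{Mar}, Ch.~IX) its commensurator $\Delta$ in $\mathrm{Isom}(\Hy)$ is discrete. Let $\Phi_0$ consist of those $\varphi\in\Phi$ with $\Gamma_\varphi\subset\Delta$. For the other $\varphi\in\Phi$, the group $\Gamma_\varphi\cap\Delta$ has infinite index in $\Delta$. Let $\Gamma_0$ be a normal subgroup of finite index in $\Delta$ contained in all $\Gamma_\varphi$, $\varphi\in\Phi_0$.

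Let $x\in\Delta$ preserve orientation. The set $Y$ is a semigroup. Choose $g,g'\in Y\cap\Gamma_0$ so that $x$ does not take the attracting point of $g'$ to the repelling point of $g$. Then $g^Nxg'^N\in Y$ for large $N$. So $Y$ meets $x\Gamma_0$, and $Y\cap\Gamma_0$ generates $\Gamma_0$. By Lemma \ref{L:N}, there is $y\in Y\cap x\Gamma_0$ which lies in no $\Gamma_\varphi$ with $\varphi\in\Phi\setminus\Phi_0$. Hence
$$
\sum_{\varphi\in\Phi_0,\ x\in\Gamma_\varphi}\mu(\varphi)=0,
$$
and this is trivially true if $x$ reverses orientation.

Taking $x=1$, we see that $\Phi_0$ contains equally many charts of $X_1$ and of $X_2$. So we may assume that $\Gamma_1,\Gamma_2\subset\Delta$. Two charts in $\Phi_0$ of the same surface differ by an element of $\Delta$. Averaging over conjugates of $x$, we obtain $\chi_1/[\Delta:\Gamma_1]=\chi_2/[\Delta:\Gamma_2]$, where $\chi_i$ is the permutation character of $\Delta/\Gamma_i$. The two length spectra are therefore proportional, in the ratio of the indices. As they are equal, $\chi_1=\chi_2$. \hfill$\Box$

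\vskip2mm

\noindent{\it Proof of Corollary B.} In case (i), some $e^\ell$ is not an algebraic unit. In case (ii) we may thus assume that all traces are algebraic integers. Then both surfaces are arithmetic by Takeuchi's criterion \cite{Ta}, which involves only the set of traces. Arithmetic surfaces with the same lengths are commensurable (\cite{R1}, \cite{PR1}). In case (iii), some curve is longer in the conjugate structure than in the given one (\cite{T2}, Theorem 3.1). So some $e^\ell$ is not a bi-Perron unit, and Theorem A applies. \hfill$\Box$

\vskip2mm

\noindent{\bf Remark 6.1.} The inequality $c>1$ was used only in \S\ref{S:D}, to obtain (\ref{E:6}) and to show that the extremal geodesics form a compact lamination. When $c\leqslant1$ for every absolute value, we have no bound on the size of the graphs carrying the almost extremal geodesics. This is what prevents us from treating the remaining surfaces.

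\end{document}
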